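# Almost global existence for three-dimensional capillary drops

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that analytic or Gevrey perturbations of size $\varepsilon$ of a spherical capillary drop exist and stay small for times $\varepsilon^{-N}$, for every $N$. No symmetry or non-resonance condition is assumed. For data of finite Sobolev regularity we obtain the lifespan $\varepsilon^{-1}|\log\varepsilon|^{\theta}$ for every $\theta<1$.

## 1. Introduction

An irrotational drop of ideal liquid, with unit density and surface tension, occupies
$$\Omega_t=\{rx:x\in S^2,\ 0\le r<\rho(t,x)\},\qquad \rho=1+\zeta .$$
Let $\Phi$ be the harmonic velocity potential and $\phi(x)=\Phi(\rho(x)x)$. Put
$$G\phi=(\rho^2\partial_r\Phi-\nabla\rho\cdot\nabla_x\Phi)|_{r=\rho}.$$
The spherical capillary water waves system is
$$
\rho^2\partial_t\zeta=G\phi,\qquad
\partial_t\phi=-\frac{|\nabla\phi|^2}{2\rho^2}+\frac{(G\phi+\nabla\rho\cdot\nabla\phi)^2}{2\rho^2(\rho^2+|\nabla\rho|^2)}-\mathcal K(\rho). \tag{1}
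$$
Here $\mathcal K$ is the sum of the principal curvatures, and the second equation holds modulo constants. As in [S1], we use *normalized* data: the volume is $4\pi/3$, and the centre of mass, the momentum and the mean of $\phi$ vanish.

### Previous results

The local theory is due to Beyer–Günther [BG], Coutand–Shkoller [CS] and Shatah–Zeng [SZ]. Shao [S1, Theorem 1.3] proved local well-posedness for small data in $H^{s+1/2}\times H^s$, $s>3$.

For data of size $\varepsilon$, the time scale of energy estimates is $\varepsilon^{-1}$. To my knowledge, no result for general data goes beyond it. The known global solutions are special ones, such as the rotating waves of [BJL1].

The frequencies $\omega_n=\sqrt{n(n-1)(n+2)}$ contain no adjustable parameter, and they have exact resonances such as $\omega_8=2\omega_5$ and $\omega_{16}=2\omega_{10}$. Shao [S2, Conjecture 2.3] conjectured a lifespan $\varepsilon^{-1-\alpha}$ for some $\alpha>0$, *provided* there are only finitely many three-wave resonances.

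For periodic gravity–capillary waves with generic surface tension, the lifespan $\varepsilon^{-N}$ is known for two-dimensional fluids [BD, BMM]. For three-dimensional fluids the best such result is $\varepsilon^{-2}$ [FMM], improving [IP].

### New results

Let $\Pi_n$ be the projection onto spherical harmonics of degree $n$.

**Theorem 1.** *Let $0<\beta<1$, $N\ge1$ and $s\ge7/2$. There are $\varepsilon_0,C>0$ such that the following holds for $0<\varepsilon\le\varepsilon_0$. Every normalized datum with*
$$\|\Pi_n\zeta_0\|_{L^2}+\|\Pi_n\phi_0\|_{L^2}\le\varepsilon e^{-n^\beta}\qquad(n\ge0)$$
*generates a unique solution of (1) in $C([-\varepsilon^{-N},\varepsilon^{-N}];H^{s+1/2}\times H^s)$. On this interval,*
$$\|\zeta(t)\|_{H^{s+1/2}}+\|\phi(t)\|_{H^s}\le\varepsilon|\log\varepsilon|^C .$$

**Theorem 2.** *Let $0<\theta<1$ and $s\ge7/2$. There are $s'$ and $\varepsilon_0>0$ such that every normalized datum of norm at most $\varepsilon\le\varepsilon_0$ in $H^{s'+1/2}\times H^{s'}$ generates a unique solution in $C([-T,T];H^{s+1/2}\times H^s)$, where $T=\varepsilon^{-1}|\log\varepsilon|^\theta$.*

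Theorem 1 covers analytic data and every Gevrey class. For such data it gives the conclusion of Shao's conjecture for every $\alpha$, without the arithmetic hypothesis. Both theorems need more regularity than the local theory. We do not claim a power gain for data of finite regularity.

### Method

Resonances split according to the squarefree part of $\omega_n^2$, an idea used by Kartashova [K]. Each class consists of integral points on a twist of one elliptic curve. A packing argument in the Mordell–Weil lattice, in the spirit of [HV], shows that each class has gaps at polynomial height. These gaps stop the resonant cascade in a Birkhoff normal form (compare [BDGS]).

At higher degrees we use averaging, as in [W, BGMR], to build an almost conserved frequency cutoff. Exponentiating it shows that the solution is exponentially small at degree $\varepsilon^{-K}$. Gronwall's inequality handles the remaining degrees.

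By reversibility we consider only $t\ge0$.

## 2. Hamiltonian setting and stability

Write
$$D=\sum n\Pi_n,\qquad P_a=\sum_{1\le n\le a}\Pi_n,\qquad P_{>a}=\sum_{n>a}\Pi_n .$$
Let $Z_1,Z_2,Z_3$ be the rotation fields, so that $\nabla f\cdot\nabla g=\sum Z_if\,Z_ig$. Unlabelled norms are $L^2$ norms or $L^2$ operator norms.

Put $q=(\rho^3-1)/3$ and $u=(q,\phi)$. Let $\mathcal H^s$ be the space of mean-zero pairs with
$$\|u\|_s^2=\sum_n \left(n^{2s+1}\|\Pi_nq\|^2+n^{2s}\|\Pi_n\phi\|^2\right)<\infty,$$
and let $V_a=P_a\mathcal H^s$. With $\mathcal C=\int_\Omega\mathbf x\,d\mathbf x=\frac14\int\rho^4x$, define
$$H=\tfrac12\int\phi\, G\phi+|\partial\Omega|-4\pi+\tfrac3{8\pi}|\mathcal C|^2,\qquad X=J\nabla H,\qquad J(q,\phi)=(\phi,-q).$$

Without the last term of $H$, the equation $\dot u=X(u)$ is (1); see [BG, BJL1]. That term adds $\frac3{4\pi}\mathcal C\cdot\mathbf x$ to the boundary pressure. Since the total capillary force vanishes, it changes the law $\ddot{\mathcal C}=0$ into $\ddot{\mathcal C}=-\mathcal C$. For normalized data $\mathcal C\equiv0$ in both systems, so they have the same solutions.

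The quadratic part of $H$ is
$$H_2=\tfrac12\sum_n(\alpha_n\|\Pi_nq\|^2+n\|\Pi_n\phi\|^2),\qquad \alpha_1=1,\quad \alpha_n=(n-1)(n+2)\ \ (n\ge2).$$
From now on $\omega_n=\sqrt{n\alpha_n}$, so $\omega_1=1$. In the symplectic coordinate
$$z=\mathcal Mu=\sum_n\left((\alpha_n/n)^{1/4}\Pi_nq+i(n/\alpha_n)^{1/4}\Pi_n\phi\right),$$
the operator $X_1=dX(0)$ is $-i\omega$, where $\omega=\sum\omega_n\Pi_n$.

We use two basic facts.

**(A) Analyticity.** *For $s\ge2$, $X$ is a bounded holomorphic map from a small complex ball in $\mathcal H^s$ to $\mathcal H^{s-3/2}$.*

Indeed, by [BJL2, Theorem 1.1], the Dirichlet–Neumann operator $H^s\to H^{s-1}$ depends analytically on small $\zeta\in H^{s+1/2}$. The rest follows from Sobolev product estimates.

**(B) Selection rule.** *A rotation-equivariant $j$-linear map sends $V_{n_1}\times\dots\times V_{n_j}$ into $V_{n_1+\dots+n_j}$.*

This holds because $f$ has degree at most $n$ exactly when $f\circ g$ is a polynomial of degree at most $n$ in the entries of $g\in SO(3)$.

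**Proposition 3.** *Let $s=\frac12+\frac32k$ with $k\ge2$ an integer. There are $c,C>0$ with the following property. Suppose $u\in C^1([0,T];V_L)$ for some $L$, with $\dot u=X(u)+f$ and $\|u\|_{s+3/2}\le\eta\le c$. If*
$$Ce^{C\eta T}\left(\|u_0-u(0)\|_s+T\sup\|f\|_s\right)\le\eta,$$
*then $\dot U=X(U)$, $U(0)=u_0$, has a solution on $[0,T]$ with $\|U\|_s\le2\eta$. It is continuous in $\mathcal H^p$ for all $p<s$. Moreover, small solutions in $C_t\mathcal H^{7/2}$ are unique.*

*Proof.* By (A), $\nabla^2H(u)$ maps $H^{5/2}\times H^2$ to $H^{1/2}\times H^1$, analytically in $u\in\mathcal H^2$. It is symmetric. Interpolation with its transpose shows that it and its $u$-derivative are bounded forms on $\mathcal H^{1/2}$. It is coercive at $u=0$, hence for small $\|u\|_2$.

Fix $n\ge L$, and set $X^{(1)}=P_nX$ and $X^{(j+1)}=dX^{(j)}X^{(1)}$. All the following bounds are uniform in $n$.

The map $X^{(k)}:V_n\subset\mathcal H^s\to\mathcal H^{1/2}$ is analytic with differential $X_1^k$ at $0$. Hence it is bi-Lipschitz on a small ball. The chain rule gives
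$$X^{(k+1)}=P_n\,dX\,X^{(k)}+N_k .$$
Here $N_k$ is a sum of terms $P_nd^jX[X^{(k_1)},\dots,X^{(k_j)}]$ with $j\ge2$ and $1\le k_i\le k-1$. These arguments lie in $\mathcal H^2$. So $N_k:\mathcal H^s\to\mathcal H^{1/2}$ is analytic and vanishes to second order.

Let $\dot U=P_nX(U)$ with $U(0)=P_nu_0$, and put $\xi=X^{(k)}(U)-X^{(k)}(u)$. Since $\|X^{(k)}(u)\|_2\lesssim\eta$, as long as $\|U\|_s\le2\eta$ we have
$$\dot\xi=JP_n\nabla^2H(U)\xi+O_{\mathcal H^{1/2}}\left(\eta\|U-u\|_s+\|f\|_s\right).$$
Let $e=\langle\nabla^2H(U)\xi,\xi\rangle\simeq\|U-u\|_s^2$. The main term drops out of $\dot e$ because $J$ is skew. Also $\|\dot U\|_2\lesssim\eta$. Thus
$$\dot e\lesssim\eta e+\|f\|_se^{1/2}.$$
Gronwall's inequality closes the bound $\|U\|_s\le2\eta$. Compactness as $n\to\infty$ gives the solution.

The difference $\xi$ of two solutions satisfies $\dot\xi=J\mathcal S\xi$, where $\mathcal S$ is the average of $\nabla^2H$ over the segment joining them. The same computation with $\langle\mathcal S\xi,\xi\rangle$ gives uniqueness. ∎

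In proving the theorems we replace $s$ by a larger number of the form $\frac12+\frac32k$. This gives continuity at the original index.

## 3. Resonances

For squarefree $d\geq1$ let $\mathcal N_d=\{n\ge1:\omega_n\in\sqrt d\,\mathbb Z\}$.

**Lemma 4 (gaps).** *For each integer $R\ge3$ there is $A\ge2$ such that, for all large $n$ and all squarefree $d\le2n^3$, some $m_d\in[n,n^A]$ satisfies $\mathcal N_d\cap(m_d,Rm_d]=\emptyset$.*

*Proof.* Let $E$ be the elliptic curve $Y^2=x(x-1)(x+2)$. Its points with $x\in\mathbb Q$ and $Y\in\sqrt d\,\mathbb Q$, together with $O$, form a subgroup $E_d$ of $E(\mathbb R)$. It is isomorphic to the group of rational points of $Y^2=x(x-d)(x+2d)$. We use three standard facts.

* By complete 2-descent [Si, X.1.4], the rank $r$ of $E_d$ is at most twice the number of primes dividing $6d$. Hence $r\le C\log n/\log\log n$ with $C$ absolute.
* The suitably normalized canonical height $\hat h$ is a positive definite quadratic form on $E_d\otimes\mathbb R$, and $\hat h(P)=h(x(P))+O(1)$ [Si, VIII.9]. Here $h(a/b)=\log\max(|a|,|b|)$ for coprime $a,b$. The $O(1)$ is absolute, because we work on the fixed curve $E(\overline{\mathbb Q})$.
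* Near $O$, the group $E(\mathbb R)$ has an additive coordinate $t$ with $x=t^{-2}(1+O(t^2))$.

Suppose there is no gap. Put $U=n^{A/2}$ and $k=\lfloor\log U/\log(16R)\rfloor$. For $1\le i\le k$ choose
$$n_i\in\mathcal N_d\cap\left((16R)^{i-1}U,\ R(16R)^{i-1}U\right].$$
Then $U<n_i\le U^2$ and $n_{i+1}\ge16n_i$. Choose points $P_i=(n_i,\pm\omega_{n_i})$ with $t_i>0$. For large $n$ we have $t_{i+1}\le t_i/3$ and $\hat h(P_i)\le3\log U$.

For every nonzero $(e_i)\in\{0,\pm1\}^k$, it follows that
$$0<\Big|\sum e_it_i\Big|\le2U^{-1/2}.$$
So $\sum e_iP_i\ne O$, and its $x$-coordinate is a rational number at least $U/5$. Its height is therefore at least $\frac12\log U$.

Thus the $2^k$ subset sums of the $P_i$ are $(\frac12\log U)^{1/2}$-separated, and they lie in a ball of radius $k(3\log U)^{1/2}$ in dimension $r$. Comparing volumes gives $2^k\le(6k)^r$.

For fixed $A$ and large $n$ we have $\log(6k)\le2\log\log n$. Hence $k\log2\le2C\log n$. This is false if $A$ is a large multiple of $\log(16R)$. ∎

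Define
$$\mathcal L_n=\bigcup_{d\le2n^3}\mathcal N_d\cap[1,m_d].$$
This set contains all positive integers up to $n$, and it lies in $[1,n^A]$.

**Corollary 5.** *Suppose $\sum_{i=1}^j\pm\omega_{n_i}=0$ with $j\le R$, and at most two of the $n_i$, counted with multiplicity, lie outside $\mathcal L_n$. Then the signs attached to those $n_i$ sum to zero.*

*Proof.* Square roots of distinct squarefree integers are linearly independent over $\mathbb Q$. So the sum vanishes within each class $\mathcal N_d$.

The ratio $\omega_m/m$ is increasing. By Lemma 4, within one class, a frequency indexed outside $\mathcal L_n$ exceeds $R$ times every frequency indexed inside. A class containing an outside index must therefore contain another one with the opposite sign. ∎

### Normal form

A nonzero sum of at most $R$ numbers $\pm\omega_m$ with $m\le\Lambda$ is an algebraic integer of degree at most $2^R$. Its conjugates are bounded by $2R\Lambda^{3/2}$. So its modulus is at least $(2R\Lambda^{3/2})^{-2^R}$.

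Apply the usual finite-dimensional Birkhoff procedure, by Lie transforms, to $H|_{V_\Lambda}$ with $\Lambda\ge2$. By (A) and this divisor bound, every loss is polynomial in $\Lambda$. We obtain a constant $C_R\geq1$ and an equivariant symplectic map $\mathcal T$, tangent to the identity, with the following properties.

* The maps $\mathcal T^{\pm1}$ are holomorphic and bounded by $1$ on the ball of radius $\Lambda^{-C_R}$.
* We have $H\circ\mathcal T^{-1}=H_2+H_{\rm res}+H_{\rm rem}$, and the vector field of $H_{\rm rem}$ is $O((\Lambda^{C_R}\|u\|)^R)$.
* $H_{\rm res}$ is a sum of resonant monomials in the coordinates of $z,\bar z$, with $3$ to $R$ factors. Its coefficients have $\ell^1$ norm at most $\Lambda^{C_R}$. Its cubic part is the resonant cubic part of $H$.

Put $\tilde z=\mathcal M\mathcal T(u)$ and
$$I_n=\sum_{m\notin\mathcal L_n}\|\Pi_m\tilde z\|^2 .$$
Then $\{I_n,H_2\}=0$. By Corollary 5,
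$$\text{every monomial of }\{I_n,H_{\rm res}\}\text{ has at least three factors indexed outside }\mathcal L_n. \tag{2}$$

### Proof of Theorem 2

Take $R=3$, $\ell=|\log\varepsilon|$, $n_*=\lceil\ell^\gamma\rceil$ and $\Lambda=\varepsilon^{-\delta}$. We fix $\gamma=(1-\theta)/(4A(s+3))$, then choose $s'$ large, and then $\delta$ small.

Let $\dot u=P_\Lambda X(u)$ with $u(0)=P_\Lambda u_0$. Conservation of $H$ gives $\|u\|_{1/2}\lesssim\varepsilon$ for all times. Hence $\tilde z=\mathcal Mu+O(\varepsilon^{1.9})$, and the remainder vector field is $O(\varepsilon^{2.9})$. Initially,
$$I_n^{1/2}\le b_n:=C\varepsilon n^{-s'}+\varepsilon^{3/2}.$$

Assume $I_n^{1/2}\le4b_n$ for all $n\ge n_*$. If $n\geq n_*$ and $m\notin\mathcal L_n$, then
$$\|\Pi_m\tilde z\|\lesssim\varepsilon m^{-s'/(2A)}+\varepsilon^{3/2}. \tag{3}$$
To see this, use $I_n$ when $m\le n^{2A}$, and use $I_{\lceil m^{1/(2A)}\rceil}$ otherwise.

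In a resonant triple $m\le m_2<m_3$ we have $\omega_m=\omega_{m_3}-\omega_{m_2}\gtrsim m_3^{1/2}$, so $m_3\lesssim m^3$. The cubic coefficients of $H$ grow polynomially, by (A). So (2) and (3) give, with $C'$ absolute,
$$|\{I_n,H_{\rm res}\}|\le CI_n\sum_{m\notin\mathcal L_n,\ m\le\Lambda}m^{C'}\|\Pi_m\tilde z\|\le\varepsilon\ell^{-2}I_n .$$
Therefore $I_n^{1/2}\le2b_n$ for $t\le\ell/\varepsilon$, which closes the bootstrap.

Use the energy bound for degrees up to $n_*^A$, and (3) above that. This gives
$$\|u\|_{s+3}\le\eta:=\varepsilon\ell^{(1-\theta)/2}.$$
The residual $f=-P_{>\Lambda}(X-X_1)(u)$ satisfies $\|f\|_s\lesssim\eta^2/\Lambda$. Also $\|u_0-u(0)\|_s\lesssim\varepsilon/\Lambda$. For $T=\ell^\theta/\varepsilon$ we have $e^{C\eta T}=\varepsilon^{-o(1)}$, so Proposition 3 applies. ∎

## 4. Approximate invariants at high degree

The rest of the paper proves Theorem 1. Since $q_0$ is a cubic polynomial in $\zeta_0$,
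$$\|P_{>n}u_0\|_p\le C_p\,\varepsilon e^{-cn^\beta}\qquad\text{for all }p,n\geq 0. \tag{4}$$

### 4.1 Parameters

Let $C_0\ge4$ be the absolute constant of Lemma 7 below. Make the following choices in order.

1. Fix $\Gamma\ge64C_0$ with $\Gamma^{\min(\beta,1/20)}\ge3/2$.
2. Let $j_*$ be the least integer with $(3/2)^{j_*}\ge\varepsilon^{-N-1}$. Fix an integer $K\ge N$ such that $L:=\varepsilon^{-K}\ge100\,\Gamma^{j_*}/\varepsilon$ for small $\varepsilon$.
3. Fix a large integer $M=M(s)$, and put $a_j=L^{-M(3/2)^j}$.
4. Put $R=4KM$, $\delta=1/(4C_R)$ and $\lambda_j=\Gamma^j\varepsilon^{-\delta}$.
5. Put $\nu=\lceil|\log\varepsilon|^{2/\beta}\rceil$ and $\mu=R(R\nu)^A$, with $A=A(R)$.

Finally take $\varepsilon$ small. Note that $\mu$ is bounded by a power of $|\log\varepsilon|$, and that $T:=\varepsilon^{-N}\le L$.

We write $O^*(b)$ for a quantity of norm at most $L^Cb$ for small $\varepsilon$, where $C$ is **absolute**. This notation absorbs $T$, every fixed constant and every fixed power of $\mu$. Only finitely many exponents $C$ occur, and $M$ is taken much larger than these and $s$.

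Fix a smooth $\vartheta$ with $0\le\vartheta\le1$, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. Put $S=\vartheta(D/L)-\Pi_0$ and
$$X^L(u)=X_1u+S(X-X_1)(Su),\qquad\mathcal A(u)=dX^L(u)P_L .$$
The field $X^L$ is Hamiltonian on $V_L$, with Hamiltonian $H_2+(H-H_2)\circ S$. We regard $\mathcal A(u)$ as an operator on all pairs of $L^2$ functions.

### 4.2 Structure of the linearization

Let $\mathfrak b=(G\phi+\nabla\rho\cdot\nabla\phi)/(\rho^2+|\nabla\rho|^2)$. In our normalization, the shape derivative formula [BJL1] reads
$$dG[\dot\rho]\phi=-G(\mathfrak b\dot\rho)-\operatorname{div}\big(\dot\rho\,(\nabla\phi-\mathfrak b\nabla\rho)\big).$$
So, apart from the projections $1-\Pi_0$, the entries of $dX(u)$ are finite sums of operators
$$c_1Gc_2,\qquad c_1\Pi_0c_2,\qquad Z^\alpha cZ^{\alpha'}\quad(|\alpha|,|\alpha'|\le1). \tag{5}$$
Each coefficient is an analytic function of the $Z$-derivatives of order at most $2$ of $\rho,\phi,G\phi$, possibly times one coordinate $x_i$. Second-order terms occur only in the entry $\partial\dot\phi/\partial q$.

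Pull the Dirichlet integral back by $rx\mapsto r\rho(x)x$. It becomes
$$\mathfrak a(U,U_1)=\int_0^1\langle\mathsf M\,\partial U,\partial U_1\rangle_{L^2(S^2)}\,dr,\qquad\partial=(r\partial_r,Z_1,Z_2,Z_3). \tag{6}$$
The matrix $\mathsf M$ is an analytic function of $(\rho,Z\rho)$, and it is the identity when $\rho=1$. We have $\langle G\phi,U_1|_{r=1}\rangle=\mathfrak a(U,U_1)$, where $U$ is the weak solution with trace $\phi$. In particular, $G:H^{1/2}\to H^{-1/2}$ is analytic in $\rho\in C^1$.

Let $\psi=\log\rho$. Testing $G$ on solid harmonics gives the Craig–Sulem type identity [CrS]
$$G\sum_j\frac{\psi^j}{j!}D^j=e^\psi\sum_j\frac{\psi^j}{j!}(D-\nabla\psi\cdot\nabla)D^j. \tag{7}$$
So each Taylor term $G_j(\psi)$ is a noncommutative polynomial in $\psi,Z_i,D$. It is a classical pseudodifferential operator, depending continuously on $\psi\in C^\infty$. Since it is bounded from $H^{1/2}$ to $H^{-1/2}$, the terms of its symbol of order greater than $1$ vanish. Hence $G_j$ is a continuous polynomial map $C^\infty\to\Psi^1$.

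Here $\Psi^m$ denotes the operators of order $m$ and type $(1,0)$. Besides the usual calculus we use two standard facts [T, Chapters VIII, XII]:

* The map $g\mapsto g(D)$ is continuous from symbols of order $m$ to $\Psi^m$.
* (Egorov) The maps $Q\mapsto e^{itD}Qe^{-itD}$, $|t|\le2\pi$, are equicontinuous on $\Psi^m$.

### 4.3 Averaging

For $y\in V_\mu$ put $Y(y)=P_\mu X(y)$. For an operator-valued function $Q$ of $y$, define
$$\mathfrak DQ=dQ(y)Y(y)+[Q(y),\mathcal A(y)].$$

**Lemma 6.** *Let $\lambda_0\le\lambda\le L/100$ and $\chi=1-\vartheta(D/\lambda)$. There are equivariant operator-valued polynomials $\mathcal J(y)$ and $W^\circ(y)$ on $V_\mu$, of degree bounded independently of $\varepsilon$, with the following properties. They hold uniformly in $\lambda$ and in $\|y\|_{1/2}\lesssim\varepsilon$.*

*(a) $\mathcal J=P_L\mathcal JP_L$ and $\mathcal M\mathcal J\mathcal M^{-1}=-iP_L+o(1)$ in operator norm.*

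*(b) $W^\circ=\chi+w\,\mathrm{Id}+W'$, where $w$ is scalar. The operators $w$ and $W'$ involve only input and output degrees in $(\lambda/4,2\lambda]$. Moreover $w=o(1)$ in $\Psi^0$, and $\mathcal MW'\mathcal M^{-1}=o(1)$ in $\Psi^{-1/2}$.*

*(c) $\mathfrak DW^\circ$ and $(\mathfrak D\mathcal J)P_{>\lambda_0}$ are $O(a_0)$. Also $\mathfrak D\mathcal J$, $d\mathcal J$ and each $\Psi^1$ seminorm of $dW^\circ$ are $O^*(1)$.*

*Proof.* We work in the coordinate $z$, with Taylor series in $y$ modulo terms of degree greater than $k$. The integer $k$ is fixed at the end.

Every coefficient below is equivariant, and each of its seminorms is $O(\mu^C)$ for some $C$, uniformly in $\lambda$ and $L$. For $\mathcal A$ this follows from §4.2, and the operations below preserve it. The terms of positive degree satisfy $Q=P_LQP_L$, so we may replace $\omega P_L$ by $\omega$ in commutators.

Let $\mathsf c$ be complex conjugation, and put
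$$\Psi_*^m=\{P\in\Psi^m:\ P-\mathsf cP\mathsf c\in\Psi^{m-1/2}\}.$$
These are the complex-linear operators that are real to leading order. We have
$$\Psi_*^m\Psi_*^{m'}\subset\Psi_*^{m+m'},\qquad[\Psi_*^m,\Psi_*^{m'}]\subset\Psi_*^{m+m'-1}.$$
By (5), the real matrix of $\mathcal A$ in the variables $(\operatorname{Re}z,\operatorname{Im}z)$ has diagonal entries of order $1$ and off-diagonal entries of order $3/2$. Hence
$$\mathcal A=-i(\omega+P+Q\mathsf c),\qquad P,Q\in\Psi_*^{3/2},\quad P(0)=Q(0)=0. \tag{8}$$

For a Taylor term $Q\in\Psi^m$, put $Q^{(l)}=\sum_n\Pi_{n+l}Q\Pi_n$. These are the Fourier coefficients of $e^{itD}Qe^{-itD}$, so they lie in $\Psi^m$. By (B), applied to $Q$ and its transpose, they vanish for $|l|>k\mu$. Define
$$F_+(Q)=\sum_lQ^{(l)}(\omega_{D+l}+\omega_D)^{-1},\qquad F_-(Q)=\sum_{l\ne0}Q^{(l)}(\omega_{D+l}-\omega_D)^{-1},$$
where the multipliers are set to zero unless $n,n+l\ge1$. The multipliers are real symbols of orders $-3/2$ and $-1/2$, with seminorms polynomial in $l$. Thus $F_+$ maps $\Psi_*^m$ to $\Psi_*^{m-3/2}$, and $F_-$ maps it to $\Psi_*^{m-1/2}$. They solve
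$$\omega F_++F_+\omega=Q,\qquad[\omega,F_-]=Q-Q^{(0)}.$$

Let $\partial_Y$ denote differentiation along $Y$. It does not raise the order or lower the Taylor degree. We have $\mathfrak DQ=[\partial_Y-\mathcal A,Q]$. Conjugating $\partial_Y-\mathcal A$ by $e^F$ replaces $\mathcal A$ by
$$e^{\operatorname{ad}F}\mathcal A+\sum_{p\ge0}\frac{(\operatorname{ad}F)^p}{(p+1)!}\partial_YF .$$
If $F$ is homogeneous of degree $j\ge1$, terms of lower degree are unchanged. The term of degree $j$ changes by $[F,-i\omega]+dF(y)X_1y$.

*Step 1: the antilinear part.* Proceed through $j=1,\dots,k$. If the antilinear term of degree $j$ is $-iQ_j\mathsf c$, use the generator $F_+(Q_j)\mathsf c\in\Psi_*^0\mathsf c$. This preserves the form (8) and lowers the order of $Q_j$ by $3/2$. Repeat until the order is at most $-k$. In the end we have $\mathcal A'=-i(\omega+P)$ plus a remainder of order $-k$.

*Step 2: averaging.* Treat $\mathcal A'$ in the same way, with generators $F_-(P_j)\in\Psi_*^1$. Their adjoint actions preserve every $\Psi_*^m$. Each conjugation lowers the order of $P_j-P_j^{(0)}$ by $1/2$. After finitely many steps the operator commutes with $D$, up to a complex-linear remainder of order $-k$.

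*Step 3: conjugating back.* Let $W^\circ$ be $\chi$ conjugated back through Steps 2 and 1. Let $\mathcal J$ be $-iP_L$ conjugated back through Step 1. Truncate both at degree $k$. Then the Taylor terms of degree at most $k$ of $\mathfrak DW^\circ$ and $\mathfrak D\mathcal J$ have order $-k$.

Undoing Step 2 keeps $\chi$ in $\Psi_*^0$. For $F,P\in\Psi_*^0$, the commutator $[F\mathsf c,P]$ has order $-1/2$. So $W^\circ$ is a real scalar operator modulo order $-1/2$. Conjugation by $\mathcal M$ changes a real scalar operator of order $0$ by one of order $-1$.

Every term of $W^\circ-\chi$, and of the Taylor polynomial of $\mathfrak DW^\circ$, contains a commutator with $\chi$. It is therefore supported on degrees within $O(\mu)$ of $[\lambda/2,\lambda]$. Terms of positive Taylor degree are $O(\varepsilon\mu^C)$. This proves (a), (b) and the $O^*(1)$ bounds in (c).

Finally, $\mathfrak DW^\circ$ and $\mathfrak D\mathcal J$ are holomorphic and $O^*(1)$ on a ball of radius $\mu^{-C}$. By Cauchy's estimates, the first two quantities in (c) are $O^*(\lambda_0^{-k}+\varepsilon^{k/2})$. This is $O(a_0)$ for a large fixed $k$. ∎

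## 5. Exponential weights

Fix $\lambda$ and $y$ as in Lemma 6, and put $B=\lambda^{1/10}$. In this section, pairs of complex functions carry the norm
$$(\lambda^{1/2}\|q\|^2+\lambda^{-1/2}\|\phi\|^2)^{1/2}.$$
This does not affect $O^*$ bounds. In this norm, $\|W'\|=o(\lambda^{-1/2})$.

Let $T_gf=f\circ g^{-1}$. Say that a bounded operator $Q$ has **type $(b,r)$** if

* $T_gQT_g^{-1}$ is a polynomial of degree at most $b$ in the entries of $g\in SO(3)$, and
* the kernel of $Q$ is supported in $|x-x'|\le r$.

Types add under composition. Multiplication by a polynomial of degree $n$ has type $(n,0)$. As in (B), an operator of type $(b,r)$ changes spherical harmonic degrees by at most $b$. Such an operator also satisfies
$$\|[T_{\exp\xi},Q]\|\le b|\xi|\,\|Q\|,\qquad\|[Z_i,Q]\|\le b\|Q\|,\qquad\|[f,Q]\|\le Cr\|f\|_{C^3}\|Q\|. \tag{9}$$

The first two bounds are Bernstein's inequality for trigonometric polynomials. For the third, note that $t\mapsto e^{itp\cdot x}Qe^{-itp\cdot x}$ is bounded and has spectrum in $[-r|p|,r|p|]$. Bernstein's inequality gives $\|[e^{ip\cdot x},Q]\|\le r|p|\|Q\|$. Now extend $f$ to $\mathbb R^3$ with $\int|p||\hat f(p)|\,dp\lesssim\|f\|_{C^3}$, and integrate in $p$.

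We need the standard semiclassical kernel bound
$$|\mathsf v_1\cdots \mathsf v_jK(x,x')|\le C_{j,p}\,\lambda^{m+2}(1+\lambda|x-x'|)^{-p}\qquad\text{for all }j,p, \tag{10}$$
where the $\mathsf v_i$ are fixed vector fields tangent to the diagonal. It holds with $m=0$ for smooth cutoffs such as $\vartheta(D/\lambda)$ [BGT, Proposition 2.1]. By composition with such a cutoff, it holds for any $Q\in\Psi^m$ supported on degrees comparable to $\lambda$, with constants given by seminorms of $Q$.

Define $W$ by multiplying the kernel of $W^\circ-1$ by $\vartheta(\lambda^2|x-x'|^2/B^2)$ and adding back the identity. This cutoff is rotation invariant and preserves (10). Since $k\mu\le B$, the operators $W$ and $dW$ have type $(B,B/\lambda)$. By Schur's test,
$$W-W^\circ=O(\lambda^{-\infty}),\qquad dW-dW^\circ=O(\lambda^{-\infty}),\qquad\|W\|\le1+o(1). \tag{11}$$

For $\tau\in\mathbb C$ write $Q^\tau=e^{\tau W}Qe^{-\tau W}$.

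**Lemma 7.** *There is an absolute constant $C_0$ such that, for small $\varepsilon$, $|\tau|\le B$ and $Q$ of type $(b,r)$,*
$$\|Q^\tau-Q\|\le(e^{2C_0|\tau|\kappa}-1)\|Q\|,\qquad\kappa=b/\lambda+r+\lambda^{-1/2}.$$

*Proof.* Cover $S^2$ by finitely many small caps. On each cap choose a plane $\mathfrak p\subset\mathfrak{so}(3)$ such that $\xi\mapsto\exp(-\xi)x$, $\xi\in\mathfrak p$, is a coordinate system near every $x$ in the cap.

By a partition of unity and (10), the truncation of the scalar operator $\chi-1+w$ is a finite sum of integrals
$$\int_{\mathfrak p}f_\xi\,T_{\exp\xi}\,d\xi,\qquad\|f_\xi\|_{C^3}\le C\lambda^2(1+\lambda|\xi|)^{-4}.$$
The constant is absolute because $w=o(1)$. The rest of $W-1$ has norm $o(\lambda^{-1/2})$. So (9) gives
$$\|[W,Q]\|\le C_0\kappa\|Q\|.$$

The operator $(\operatorname{ad}W)^jQ$ has type $(b+jB,r+jB/\lambda)$. By iteration,
$$\|(\operatorname{ad}W)^jQ\|\le\|Q\|\prod_{i=0}^{j-1}C_0(\kappa+2iB/\lambda).$$
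Multiply by $|\tau|^j/j!$ and sum over $j\ge1$. The binomial series gives
$$\|Q^\tau-Q\|\le\left((1-2C_0|\tau|B/\lambda)^{-\kappa\lambda/(2B)}-1\right)\|Q\|.$$
Since $2C_0|\tau|B/\lambda\le\frac12$, the claim follows. ∎

Put $P_-=\Pi_0+P_{\lambda/8}$, $P_+=P_{>4\lambda}$ and
$$|u|_\sigma=\sum_ne^{\sigma n}\|\Pi_nu\|_{10}.$$

**Lemma 8.** *Let $|\tau|\le B$.*

*(a) The operators $e^{\tau W}P_-$, $P_-e^{\tau W}$, $e^{\tau(W-1)}P_+$ and $P_+e^{\tau(W-1)}$ have norm at most $2$.*

*(b) There is an absolute $c>0$ such that, if $2C_0|\tau|/\lambda\le\sigma\le1$ and $u,u'\in V_{L/2}$ satisfy $|u|_\sigma,|u'|_\sigma\le c$, then*
$$\mathcal A(u)^\tau=O^*(1),\qquad\mathcal A(u)^\tau-\mathcal A(u')^\tau=O^*(|u-u'|_\sigma).$$

*Proof.* (a) The operator $W^\circ$ vanishes on degrees at most $\lambda/4$, and $W$ changes degrees by at most $B$. So $\|W^jP_-\|\le\|W-W^\circ\|^j$ for $j\le\lambda/(8B)$. The remaining terms of the exponential series sum to at most
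$$\sum_{j>\lambda/(8B)}(2B)^j/j!=o(1).$$
The other three cases are the same, using also that $W^\circ=1$ on degrees above $2\lambda$.

(b) We prove the first bound for complex $u$. The second then follows from Cauchy's estimate, after decreasing $c$. Constant matrices have type $(0,0)$, so it suffices to treat the factors in (5) and the cutoffs.

*Rotation fields.* The operator $[W,Z_i]$ has type $(B,B/\lambda)$ and norm at most $2B$. By Lemma 7 and (11),
$$Z_i^\tau-Z_i=\int_0^\tau[W,Z_i]^{\tau'}d\tau'=\tau[W^\circ,Z_i]+O(B^3\lambda^{-1/2}).$$
The first term has norm $O(B^2)$ and involves only degrees above $\lambda/4$. Hence $Z_i^\tau-Z_i$ is $O(B^2)$ on $L^2$. It is $o(1)$ both from $H^1$ to $L^2$ and from $L^2$ to $H^{-1}$.

*Coefficients.* Let $f(u)$ be a coefficient in (5), one of its first $Z$-derivatives, or an entry of $\mathsf M$. Evaluate its $j$-linear Taylor term on $\Pi_{n_1}u,\dots,\Pi_{n_j}u$. By (7), the result is a polynomial of degree at most $1+\sum n_i$. By analyticity, its sup norm is at most $C^{j+1}\prod\|\Pi_{n_i}u\|_{10}$. Applying Lemma 7 and summing gives
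$$\|f(u)^\tau-f(0)^\tau\|\lesssim|u|_\sigma,\qquad\|f(0)^\tau\|\lesssim1.$$
For the coefficients in (5), the identity
$$[Z_i,f^\tau]=(Z_if)^\tau-[Z_i^\tau-Z_i,f^\tau]$$
then shows that $f^\tau$ is $O^*(1)$ on $H^{\pm1}$.

*The operator $G$.* The operator $G^\tau$ is the boundary operator of a modified form (6). In it, $\mathsf M$ is replaced by $\mathsf M^\tau$, and $Z_i$ is replaced by $Z_i^\tau$ in the first argument and by $-(Z_i^\tau)^*$ in the second.

By the preceding bounds, this form is a small perturbation of $\int_0^1\langle\partial U,\partial U_1\rangle dr$, relative to the squared norm $\int_0^1(\|\partial U\|^2+\|U\|^2)dr$. Hardy's inequality
$$\int_0^1|U|^2dr\le4\int_0^1|r\partial_rU|^2dr\qquad(U|_{r=1}=0)$$
makes it coercive on functions with zero trace. Extending boundary data as constants in $r$, we conclude that $G^\tau:H^1\to H^{-1}$ is uniformly bounded.

*Cutoffs.* Since $\Pi_0=P_-\Pi_0P_-$, part (a) bounds $\Pi_0^\tau$. It also bounds $S^\tau$, because
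$$S=1-\Pi_0-P_+(1-\vartheta(D/L))P_+ .$$
For $n\ge2L$, both $\Pi_nS^\tau$ and $S^\tau\Pi_n$ have norm at most
$$e^{2B}\sum_{j\ge n/(2B)}(2B)^j/j!\le n^{-3}.$$
So $S^\tau$ is $O(L)$ from $L^2$ to $H^1$ and from $H^{-1}$ to $L^2$. The same holds for $P_L^\tau$.

Every conjugated operator in (5) is therefore $O^*(1)$ from $H^1$ to $H^{-1}$. Since
$$\mathcal A(u)=P_LX_1P_L+S(dX(u)-X_1)S,$$
the bound follows. ∎

## 6. Proof of Theorem 1

Let $\dot u=X^L(u)$ with $u(0)=P_Lu_0$. Fix a large constant $C_1$. Let $[0,T_*]\subset[0,T]$ be the maximal interval on which
$$\|u\|_{1/2}\le C_1\varepsilon,\qquad\|P_{>\mu}u\|\le a_0. \tag{12}$$
By (4), both inequalities are strict at $t=0$. On this interval,
$$\|u\|_p\lesssim\varepsilon\mu^p\qquad(1/2\le p\le2s+10). \tag{13}$$
In particular $(H-H_2)(Su)=o(\varepsilon^2)$. So conservation of the truncated Hamiltonian strictly improves the first bound in (12).

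Put $y=P_\mu u$. Then $\dot y=Y(y)+O^*(a_0)$.

### Step 1: the tail is exponentially small

We claim that on $[0,T_*]$,
$$\|P_{>\lambda_j}u\|\le a_j\qquad(0\le j\le j_*). \tag{14}$$
The case $j=0$ follows from (12). Assume (14) up to the index $j$. Put
$$\ell_j=\log(1/a_j),\qquad\sigma=\frac{\ell_j}{4\lambda_j},\qquad\bar u=P_{\lambda_j}u,\qquad v=u-\bar u .$$

We have $\sigma\mu\le1$ and $\sigma\lambda_0\le\ell_0/4$. For $i<j$ we also have $\sigma\lambda_{i+1}\le\ell_{i+1}/4\le\ell_i/2$. Hence
$$|y|_\sigma=o(1),\qquad|\bar u-y|_\sigma=O^*(a_0^{1/2}). \tag{15}$$
By (A) and (B), it follows that
$$\|P_{>n}X(\bar u)\|_{1/2}+\|P_{>n}X^L(\bar u)\|_{1/2}\le e^{-\sigma n}\qquad\text{for all }n. \tag{16}$$

Now let $j<j_*$. Take $\lambda=\lambda_{j+1}/4$, $h=\frac74\ell_j$ and $W=W(y(t))$. The choice of $\Gamma$ and (11) give
$$h\le B^{1/2},\qquad2C_0h/\lambda\le\sigma,\qquad e^{-\sigma\lambda/8}\le a_j^2,\qquad e^{hW}=O^*(a_j^{-2}).$$

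**The forcing.** Taylor expansion at $\bar u$ gives
$$\dot v=\mathcal A(\bar u)v+F,\qquad F=X^L(\bar u)-\partial_t\bar u+O^*(a_j^2).$$
Here $F=O^*(1)$. Since $\lambda_j\le\lambda/8$, (16) gives $(1-P_-)F=O^*(a_j^2)$. So $e^{hW}F=O^*(1)$ by Lemma 8(a). By (4) we have $\|v(0)\|\le a_j^2$, so $e^{hW}v(0)=O^*(1)$ as well.

**The conjugated equation.** Let $\mathcal E=\dot W+[W,\mathcal A(y)]$. By Lemma 6(c) and (11), $\mathcal E=O^*(a_0)$. Hence $\mathcal E^\tau=O^*(a_0)$ for $|\tau|\le1$.

For $|\tau|\le B$ we have $\mathcal E^\tau=O^*(1)$. This follows from Lemma 7 applied to $\dot W$, and Lemma 8(b) applied to $y$ with the radius $2C_0B/\lambda\le1/\mu$. Hadamard's three circles theorem now gives
$$\mathcal E^\tau=O^*(a_0^{1/2})\qquad(|\tau|\le B^{1/2}).$$

The function $\xi=e^{hW}v$ solves
$$\dot\xi=\mathcal A(y)\xi+\Big(\int_0^h\mathcal E^\tau d\tau+\mathcal A(\bar u)^h-\mathcal A(y)^h\Big)\xi+e^{hW}F.$$
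Put $\Xi=\sup_{[0,T_*]}\|\xi\|$. By (15) and Lemma 8,
$$\dot\xi=\mathcal A(y)\xi+O^*(1+a_0^{1/2}\Xi),\qquad P_-\xi=O^*(1). \tag{17}$$

**The energy estimate.** Since $\mathcal A=P_L\mathcal AP_L$, integrating (17) gives $(1-P_L)\xi=O^*(1+a_0^{1/2}\Xi)$.

For the other component, use
$$e=\langle J\xi,\mathcal J(y)\xi\rangle\simeq\|\mathcal MP_L\xi\|^2,$$
where the equivalence is Lemma 6(a). Since $\mathcal A(y)$ is Hamiltonian,
$$\dot e=\langle J\xi,(\dot{\mathcal J}+[\mathcal J,\mathcal A(y)])\xi\rangle+O^*(\Xi+a_0^{1/2}\Xi^2).$$
By Lemma 6(c) and the bound on $P_-\xi$, the first term is $O^*(\Xi+a_0\Xi^2)$. Integrating in time, we obtain
$$\Xi^2=O^*(1+\Xi+a_0^{1/2}\Xi^2).$$
Since $M$ is large, $\Xi=O^*(1)$. Lemma 8(a) then gives
$$P_{>\lambda_{j+1}}u=e^{-h}P_+e^{-h(W-1)}\xi=O^*(a_j^{7/4}).$$
The norm is therefore at most $a_j^{3/2}=a_{j+1}$. All bounds are uniform in $j$, so (14) follows.

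### Step 2: closing the bootstrap

By (14), the function $u^\flat=P_{\lambda_1}u$ satisfies
$$\dot u^\flat=P_{\lambda_1}X(u^\flat)+O^*(a_1).$$
Apply the normal form of Section 3 to $u^\flat$, with $\Lambda=\lambda_1$ and $n=R\nu$. By our choice of $R$ and $\delta$, the remainder vector field is $O^*(a_0^2)$. So are the errors made in replacing $\mathcal T^{\pm1}$ by their Taylor polynomials of degree $R$.

By (4), $\|P_{>\nu}u_0\|\le a_0^2$. By (B), the Taylor polynomial of $\mathcal T$ maps $V_\nu$ into $V_n$. Hence $I_n(0)^{1/2}=O^*(a_0^2)$.

By (2),
$$\dot I_n=O^*(I_n^{3/2}+a_1I_n^{1/2}).$$
As long as $I_n^{1/2}\le a_0$, integration gives $I_n^{1/2}=O^*(a_1)$, which is much smaller than $a_0$. So this bound holds on all of $[0,T_*]$.

Since $\mathcal L_n\subset[1,n^A]$, we get $P_{>n^A}\mathcal T(u^\flat)=O^*(a_1)$. Now apply (B) to $\mathcal T^{-1}$ and recall that $\mu=Rn^A$. We find
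$$P_{>\mu}u=O^*(a_1)=O^*(a_0^{3/2}).$$
This strictly improves the second bound in (12). Therefore $T_*=T$.

### Step 3: removing the truncation

Let $f=X^L(u)-X(u)$, and take $j=j_*$ in (14) and (16). Since $\bar u\in V_{L/100}$,
$$X^L(\bar u)-X(\bar u)=(S-1)X(\bar u).$$
This has $\mathcal H^{1/2}$ norm at most $e^{-\sigma L/2}\le a_{j_*}$. Hence $\|f\|_{1/2}=O^*(a_{j_*})$.

By (13) and (A), $\|f\|_{2s}\le1$. Interpolation, (4) and the definition of $j_*$ give
$$\sup_{[0,T]}\|f\|_s+\|u_0-u(0)\|_s\le\exp(-\varepsilon^{-N-1}).$$

Proposition 3 therefore applies with $T=\varepsilon^{-N}$ and $\eta=C\varepsilon\mu^{s+2}$. It gives the exact solution on $[0,T]$, with $\mathcal H^s$ norm at most $2\eta\le\varepsilon|\log\varepsilon|^{C}$. Returning to $\zeta=(1+3q)^{1/3}-1$ proves Theorem 1. ∎
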